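\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title[Uniform-in-time chaos for signed viscous vortices]{Uniform-in-time propagation and generation of chaos for viscous vortices with circulations of both signs}
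\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the stochastic point vortex approximation of the Navier--Stokes equation in the plane, with arbitrary bounded circulations of either sign and at any viscosity. We prove that the relative entropy between the law of the $N$ vortices and its mean-field approximation stays bounded uniformly in $N$ and in time, and that the initial entropy is forgotten at a polynomial rate. The empirical vorticity therefore approximates sign-changing solutions with error $N^{-1/2}$ for all time. Earlier estimates for this model deteriorate with time, or require identical vortices. As in the work of Rosenzweig and Serfaty, we measure the entropy in self-similar coordinates, where the system is confined. For unequal circulations the Gaussian is not invariant there, and the Gr\"onwall argument does not close. We replace it by a decomposition of the law according to the size of its density, which lets us use the linear stability of the Oseen vortex on one part and its global stability on another. We also show that the rescaled vortices converge, for every choice of circulations, to a unique law whose entropy relative to the Gaussian is bounded independently of $N$.
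\end{abstract}

\maketitle

\section{Introduction}
The viscous vortex model is the system of $N\ge2$ SDEs
\begin{equation}\label{eq:SDE}
dx_i=\frac1N\sum_{j\ne i}a_jK(x_i-x_j)\,dt+\sqrt2\,dW_i,\qquad K(x):=\frac{x^\perp}{2\pi|x|^2},
\end{equation}
for points $X=(x_1,\dots,x_N)\in(\R^2)^N$. The $W_i$ are independent planar Brownian motions, and the real numbers $a_i$ are the \emph{circulations}. We have set the viscosity to $1$, which can be done by dividing the circulations by it. Osada \cite{Os1} proved that, for any circulations and any distinct initial points, the vortices almost surely never collide and \eqref{eq:SDE} has a unique global solution. We denote its law by $f^t$.

The system goes back to Chorin \cite{Ch} as a particle approximation of the Navier--Stokes equation. The \emph{empirical vorticity} $\om_N^t:=\frac1N\sum_ia_i\delta_{x_i^t}$ should be close to the solution of
\begin{equation}\label{eq:NS}
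\p_t\om+u\cdot\nabla\om=\Delta\om,\qquad u=K*\om,\qquad (t,x)\in\R_+\times\R^2,
\end{equation}
which is globally well posed in $L^1$ \cite{BA}. \emph{Propagation of chaos} is the statement that $f^t$ stays close to the product $\rho^t:=\mu_1^t\otimes\cdots\otimes\mu_N^t$ of probability densities carried by the fluid,
\begin{equation}\label{eq:tracer}
\p_t\mu_i+u\cdot\nabla\mu_i=\Delta\mu_i .
\end{equation}
One speaks of \emph{generation of chaos} if this closeness appears for large times even when it is absent initially.

Convergence on bounded time intervals was proved by Marchioro--Pulvirenti \cite{MP} with a cutoff, by Osada \cite{Os3} without cutoff, and by Fournier--Hauray--Mischler \cite{FHM} for general circulations and data of finite entropy. These results give no rate for \eqref{eq:SDE}. For \emph{identical} vortices there is now a quantitative theory. Jabin--Wang \cite{JW} bounded the relative entropy on the torus, and Guillin--Le Bris--Monmarch\'e \cite{GLM} made the bound uniform in time. Feng--Wang \cite{FW1} treated the plane on bounded time intervals. Rosenzweig--Serfaty \cite{RS} showed that self-similar coordinates give uniform propagation and generation of chaos in the plane, given decay estimates of the kind proved by Monmarch\'e--Ren--Wang \cite{MRW}.

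In the plane, identical vortices can only represent a vorticity of one sign. Dipoles and flows of finite energy, for example, need circulations of both signs. In that case relative entropy estimates were obtained by Wynter \cite{Wy} on the torus and by Feng--Wang \cite{FW2} in the plane, with constants that grow without bound in time. Less is known about large times even at fixed $N$. Fontbona--Jourdain \cite{FJ} proved convergence of the rescaled vortices when all circulations have the same sign, and for mixed signs when $N=2$. To our knowledge, it has remained open whether the vortex approximation of a sign-changing planar flow is accurate uniformly in time. We prove that it is, with the optimal rate for the empirical vorticity and with no restriction on the Reynolds number.

\subsection{Relative entropy in self-similar coordinates}
For probability densities $f,g$ let $H(f|g):=\int f\log\frac fg$. We do not divide by $N$. Thus a bound $H=O(1)$ on $(\R^2)^N$ is the bound $O(1/N)$ for the normalized entropy of \cite{JW,RS}.

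Following \cite{GW,FJ,RS}, we set $\xi:=x/\sqrt{1+t}$ and $\tau:=\log(1+t)$, and rescale all densities so that their mass is preserved. Relative entropies and $L^1$ norms are unchanged. A superscript $\tau$ indicates these coordinates. The configuration $\Xi=(\xi_1,\dots,\xi_N)$ solves the autonomous, confined system
\begin{equation}\label{eq:SDEss}
d\xi_i=\Big(-\frac{\xi_i}2+b_i\Big)d\tau+\sqrt2\,dW_i,\qquad b_i:=\frac1N\sum_{j\ne i}a_jK(\xi_i-\xi_j),
\end{equation}
and we write $S_s$ for its semigroup acting on laws. With $\Lc:=\Delta-\frac12\xi\cdot\nabla$, both $\om^\tau$ and $\mu_i^\tau$ solve
\begin{equation}\label{eq:MFss}
\p_\tau\mu+u\cdot\nabla\mu=\Lc^*\mu,\qquad u=K*\om^\tau .
\end{equation}
Let
\[
G(\xi):=\frac1{4\pi}e^{-|\xi|^2/4},\qquad \Theta:=K*G,\qquad \gamma:=G^{\otimes N}.
\]
For every $\alpha\in\R$, the choice $\om=\alpha G$, $\mu_i=G$ is stationary. This is the \emph{Oseen vortex}.

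The method of \cite{RS} uses the Gaussian logarithmic Sobolev inequality (LSI) as a source of decay. It works because the interaction does not see the Gaussian: for identical vortices, $\gamma$ is exactly invariant for \eqref{eq:SDEss}. For general circulations,
\begin{equation}\label{eq:obstruction}
\sum_i\xi_i\cdot b_i=\frac1N\sum_{i<j}(a_j-a_i)\,\xi_i\cdot K(\xi_i-\xi_j),
\end{equation}
so $\gamma$ is invariant only if all the $a_i$ are equal. The term \eqref{eq:obstruction} is singular, does not decay in time, and has a size proportional to the Reynolds number. The Gr\"onwall argument then gives only a bound growing like a power of $t$.

\subsection{Main result}
Fix $A\ge1$, which may be arbitrarily large. We assume that
\begin{equation}\label{eq:hyp}
|a_i|\le A,\qquad |\om^0|\le AG,\qquad A^{-1}\le\frac{\mu_i^0}G\le A,\qquad \Big|\nabla\frac{\mu_i^0}G\Big|\le A\qquad(1\le i\le N).
\end{equation}
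The mismatch between the particles and the initial vorticity is measured by
\[
\ee:=\Big\|\frac1N\sum_ia_i\mu_i^0-\om^0\Big\|_{L^1},\qquad \Lambda:=1+N\ee^2 .
\]

\begin{mthm}\label{thm:main}
There are $C,c>0$, depending only on $A$, with the following property. For every $N\ge2$, all data satisfying \eqref{eq:hyp}, every initial law $f^0$, and all $t\ge0$,
\begin{equation}\label{eq:main}
H(f^t|\rho^t)\le C\Big(\Lambda+\frac{H(f^0|\rho^0)}{(1+t)^c}\Big).
\end{equation}
Consequently, for every bounded measurable $\varphi:\R^2\to\R$,
\begin{equation}\label{eq:emp}
\E\,\big|\jp{\om_N^t-\om^t,\varphi}\big|^2\le\frac{C\|\varphi\|_{L^\infty}^2}N\Big(\Lambda+\frac{H(f^0|\rho^0)}{(1+t)^c}\Big).
\end{equation}
\end{mthm}

The order $1/N$ in \eqref{eq:emp} is that of independent sampling, so it cannot be improved. Every $\om^0=hG$ with $h$ bounded and Lipschitz can be represented with $\Lambda=O(1)$. Indeed, put $b:=1+\|h\|_{L^\infty}$ and $a_\pm:=\int(b\pm h)G$, and give each half of the vortices the circulation $\pm a_\pm$ and the density $(b\pm h)G/a_\pm$. This covers all compactly supported Lipschitz vorticities.

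The theorem also applies to random circulations, the setting of \cite{FHM,FW2}.

\begin{cor}\label{cor:iid}
Let $\nu$ be a probability measure on $[-A,A]$, and let $(\mu_a^0)$ be a measurable family of probability densities satisfying the last two conditions in \eqref{eq:hyp}. Put $\om^0:=\int a\mu_a^0\,d\nu(a)$ and $g^t:=\nu(da)\mu_a^t(dx)$. If the pairs $(a_i,x_i^0)$ are independent with law $g^0$, then the law $P_{N,k}^t$ of the first $k$ pairs $(a_i,x_i^t)$ satisfies
\[
\sup_{t\ge0}H\big(P^t_{N,k}\,\big|\,(g^t)^{\otimes k}\big)\le C\,\frac kN,\qquad 1\le k\le N .
\]
\end{cor}

Taking the Oseen vortex as reference, we obtain generation of chaos from every configuration, as well as the large-time limit for mixed signs and any $N$.

\begin{cor}\label{cor:oseen}
Let $|a_i|\le A$, let $X^0$ be any configuration of distinct points, and let $\bar f^t$ be the law of $X^t/\sqrt{1+t}$. Then
\[
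H(\bar f^t|\gamma)\le C\Big(1+\frac{N+|X^0|^2}{t^c}\Big),\qquad t\ge1 .
\]
Moreover, \eqref{eq:SDEss} has a unique invariant law $\pi$ on the configurations of distinct points. It satisfies $H(\pi|\gamma)\le C$, and $\bar f^t\to\pi$ in total variation as $t\to\infty$.
\end{cor}

\begin{remark}
One step of the proof uses compactness, so $C$ and $c$ are not explicit. We do not claim that the rate $k/N$ for marginals is optimal. On bounded time intervals and at large viscosity, it is improved in \cite{FW2}.
\end{remark}

\subsection{Strategy of proof}
We first write the entropy production in terms of a locally bounded kernel. This takes the place of the $\dot W^{-1,\infty}$ representation of $K$ in \cite{JW}, and needs only one derivative of $\log\mu_i$. We then split the law into three parts, according to the size of $\frac1N\log(f/\rho)$.
\begin{enumerate}
\item Where this quantity is small, macroscopic deviations stay exponentially unlikely for a long time. The vorticity fluctuation then follows the equation linearized at the Oseen vortex, which is stable for every circulation \cite{GW}. Together with the LSI, this halves the entropy.
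\item Where it is of order one, the qualitative mean-field limit of \cite{FHM} and the global stability of the Oseen vortex halve the entropy.
\item Where it is large, the confinement alone does so.
\end{enumerate}
The three parts need different times, and convexity of the entropy allows us to recombine them. Linear stability has been used before to obtain uniform-in-time estimates for regular interactions, notably by Delarue--Tse \cite{DT}.

\subsection{Organization of paper}
Section \ref{sec:SS} contains the estimates in self-similar coordinates: bounds for the mean-field equation, an entropy bound of order $N$, and the dissipation inequalities. Section \ref{sec:MAIN} proves the contraction estimates, and then Theorem \ref{thm:main} and its corollaries.

Constants $C,c>0$ depend only on $A$ and may change from line to line. Further dependence is shown by subscripts. We write $\jp x:=(1+|x|^2)^{1/2}$. All kernels are set to zero on the diagonal.

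\section{Estimates in self-similar coordinates}\label{sec:SS}

\subsection{The mean-field equation}
We need a version of the theorem of Gallay--Wayne \cite{GW} that is uniform over the data.

\begin{lemma}\label{lem:MF}
Let $\om$ solve \eqref{eq:NS} with $\|\om^0\|_{L^1}\le A$, and put $\alpha:=\int\om^0$. Let $\mu$ be a probability density solving \eqref{eq:tracer}. If $\int|x|^2(|\om^0|+\mu^0)\le R$, then
\begin{equation}\label{eq:MFconv}
\|\om^\tau-\alpha G\|_{L^1}+\|\mu^\tau-G\|_{L^1}\le C_Re^{-c\tau}.
\end{equation}
Under \eqref{eq:hyp}, we have moreover, for all $\tau\ge0$,
\begin{equation}\label{eq:ratio}
|\om^\tau|\le C,\qquad C^{-1}\le\frac{\mu_i^\tau}G\le C,\qquad |\nabla\log\mu_i^\tau|\le C\jp\xi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma(t,x,y)$ be the fundamental solution of \eqref{eq:tracer} between times $0$ and $t$. Since $\|\om^t\|_{L^1}\le A$, Osada's estimates \cite{Os2,GMO} provide $C$ and $\beta\in(0,1)$, depending only on $A$, such that
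\[
0\le\Gamma(t,x,y)\le\frac Ct e^{-\frac{|x-y|^2}{Ct}},\qquad |\Gamma(t,x,y)-\Gamma(t,x,y')|\le\frac Ct\Big(\frac{|y-y'|}{\sqrt t}\Big)^\beta .
\]
Taking a geometric mean gives $\|\Gamma(t,\cdot,y)-\Gamma(t,\cdot,0)\|_{L^1}\le C(|y|/\sqrt t)^{\beta/2}$. Hence every solution $z$ of \eqref{eq:MFss} with zero integral satisfies
\begin{equation}\label{eq:forget}
\|z^\tau\|_{L^1}\le Ce^{-c\tau}\int\jp y^2|z^0|\,dy .
\end{equation}

Let $m$ solve \eqref{eq:MFss} with $m^0=G$, so that $m^\tau\le Ce^{-|\xi|^2/C}$. Since $\int m\,\xi\cdot K*m=0$ by symmetrization, the Gaussian LSI and \eqref{eq:forget} give
\[
\frac d{d\tau}H(m|G)=-\int m\Big|\nabla\log\frac mG\Big|^2+\frac12\int m\,\xi\cdot K*(\om-\alpha m)\le-H(m|G)+C_Re^{-c\tau}.
\]
By Pinsker's inequality, $\|m^\tau-G\|_{L^1}\le C_Re^{-c\tau}$. Applying \eqref{eq:forget} to $\om-\alpha m$ and $\mu-m$ proves \eqref{eq:MFconv}.

Under \eqref{eq:hyp}, we also have $|\om^\tau|\le Ce^{-|\xi|^2/C}$, so $u$ is bounded. Since $\xi\cdot\Theta=0$ and $(\xi-y)\cdot K(\xi-y)=0$,
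\[
\xi\cdot u(\xi)=\int y\cdot K(\xi-y)\,(\om^\tau-\alpha G)(y)\,dy .
\]
Interpolating between \eqref{eq:MFconv} and the Gaussian bound, we get $\|\xi\cdot u\|_{L^\infty}\le Ce^{-c\tau}$. The ratio $r:=\mu_i/G$ solves
\[
\p_\tau r=\Lc r-u\cdot\nabla r+\tfrac12(\xi\cdot u)\,r ,
\]
so $C^{-1}\le r\le C$ by the maximum principle. Mehler's formula gives
\[
\|\nabla e^{s\Lc}h\|_{L^\infty}\le\min\big(\|\nabla h\|_{L^\infty},\,Cs^{-1/2}\|h\|_{L^\infty}\big).
\]
Duhamel's formula and the singular Gr\"onwall lemma, on time intervals of length one, then give $|\nabla r|\le C$.
\end{proof}

From now on we assume \eqref{eq:hyp}. As in \cite{GLM,RS}, Holley--Stroock perturbation and tensorization \cite{BGL} give $\lambda=\lambda(A)\in(0,1]$ such that, for all probability densities $g$ on $(\R^2)^N$,
\begin{equation}\label{eq:LSI}
2\lambda H(g|\rho^\tau)\le\int g\,\Big|\nabla\log\frac g{\rho^\tau}\Big|^2 .
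\end{equation}
We will often use the entropy inequality
\begin{equation}\label{eq:DV}
\E_g[Y]\le H(g|\rho^\tau)+\log\E_{\rho^\tau}[e^Y].
\end{equation}
For example, it gives $\E_g|\Xi|^2\le C(H(g|\rho^\tau)+N)$.

\subsection{An entropy bound of order $N$}
We carry out entropy computations with $K$ replaced by
\[
K^\kappa(x):=\theta(|x|/\kappa)K(x),
\]
where $\theta$ is smooth, takes values in $[0,1]$, vanishes near $0$, and equals $1$ on $[1,\infty)$. The interaction is then smooth and bounded, and the computations are classical. The two systems coincide until two vortices come within distance $\kappa$. As there are no collisions, the laws converge in total variation when $\kappa\to0$. Upper bounds on entropies and $L^q$ norms pass to the limit by lower semicontinuity.

The next lemma adapts Nash's moment bound \cite{Na}, keeping track of the dimension.

\begin{lemma}\label{lem:Nash}
For every probability density $g$ and all $\sigma,s\ge0$,
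\begin{equation}\label{eq:Nash}
H(S_sg|\rho^{\sigma+s})\le C_0\big(N+e^{-s/2}H(g|\rho^\sigma)\big),
\end{equation}
where $C_0$ depends only on $A$. If \eqref{eq:SDE} starts from a configuration $X^0$ of distinct points, the law of $X^1/\sqrt2$ has entropy at most $C(N+|X^0|^2)$ relative to $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{eq:ratio}, entropies relative to $\rho^\tau$ and to $\gamma$ differ by at most $CN$, so we may work with $\gamma$. For $f=S_sg$, put
\[
\mathsf S:=\int f\log f,\qquad J:=\int\frac{|\nabla f|^2}f,\qquad M:=\int|\Xi|^2f .
\]
We have $K^\kappa=\dv(\psi\,x\otimes K)$, where $\psi(x):=|x|^{-1}\int_0^{|x|}\theta(r/\kappa)\,dr\in[0,1]$. Hence $b_i=\dv_{\xi_i}V_i$ for a traceless matrix $V_i$ with $|V_i|\le A/2\pi$. Integrating by parts,
\[
\mathsf S'=-J+N,\qquad M'\le-M+4N+\frac A\pi\sqrt{JM}\le-\frac M2+4N+A^2J .
\]
The Gaussian LSI implies $\mathsf S\le J$. Therefore $\Ec:=\mathsf S+M/(4A^2)$ satisfies
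\begin{equation}\label{eq:Ec}
\Ec'\le-\tfrac12\Ec+2N .
\end{equation}
Clearly $\Ec\le H(f|\gamma)$. Comparing $f$ with a wider Gaussian gives $\mathsf S+M/(8A^2)\ge-CN$, and hence $H(f|\gamma)\le(1+2A^2)\Ec+CN$. This proves \eqref{eq:Nash}.

For the second assertion, use the variables $(x_i-x_i^0)/\sqrt t$ and $\log t$. The drift has the same structure, so \eqref{eq:Ec} holds for all $\log t\in\R$. At fixed $\kappa$, Girsanov's theorem shows that the entropy relative to $\gamma$ in these variables tends to $0$ as $t\to0$. Thus $\Ec\le4N$ at $t=1$. This bounds $\mathsf S$ and $\E|X^1-X^0|^2$ by $CN$, and the assertion follows.
\end{proof}

\subsection{A locally bounded kernel}
Fix a smooth radial function $\chi$ with $\indic_{B_{1/2}}\le\chi\le\indic_{B_1}$. For $0<\delta\le\frac12$, let $\ell(y):=\min(\delta,1/|y|)$ and $L:=1/(2\delta)$. At each time $\tau$, define
\begin{equation}\label{eq:Z}
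Z_i(x,y):=K(x-y)\Big(1-\chi\Big(\frac{x-y}{\ell(y)}\Big)\frac{\mu_i(y)}{\mu_i(x)}\Big).
\end{equation}
A radial multiple of $K$ is divergence-free. Therefore
\begin{equation}\label{eq:divfree}
\dv_x\big[\mu_i(x)\big(K(x-y)-Z_i(x,y)\big)\big]=0 .
\end{equation}
Let $K_\delta:=(1-\chi(\cdot/\delta))K$, which is smooth with bounded derivatives. We claim that $Z_i=Z^\flat+Z_i^\sharp$, where
\begin{equation}\label{eq:Zsplit}
Z^\flat(x,y):=\indic_{|x|\le L}K_\delta(x-y),\qquad |Z_i^\sharp(x,y)|\le C\jp x\big(\indic_{|x-y|\le\delta}+\indic_{|x|>L}\big),
\end{equation}
with $C$ independent of $\delta$. To see this, write $Z_i=(1-\chi)K+\chi K\,(1-\mu_i(y)/\mu_i(x))$. On the support of the cutoff, \eqref{eq:ratio} gives $|1-\mu_i(y)/\mu_i(x)|\le C\jp x|x-y|$, which bounds the second term. The first term equals $K_\delta(x-y)$ if $|x|\le L$. It is always at most $C(\delta^{-1}+\jp x)$, hence at most $C\jp x$ if $|x|>L$. In particular $|Z_i|\le C_\delta\jp x$.

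The entropy production will be bounded by
\[
Q:=\sum_i|Y_i|^2,\qquad Y_i:=\int Z_i(\xi_i,y)\,(\om_N-\om)(dy).
\]
Put $\bar\om:=\frac1N\sum_ia_i\mu_i$ and $\eta:=\om_N-\bar\om$. Under $\rho^\tau$, the fluctuation $\eta$ is centered. The difference $\bar\om-\om$ solves \eqref{eq:MFss}, so $\|\bar\om-\om\|_{L^1}\le\ee$ at all times. Let $Q^\flat$ and $Q^\sharp$ be defined like $Q$, with the kernels $Z^\flat$ and $Z_i^\sharp$, and with $\eta$ in place of $\om_N-\om$. Then
\begin{equation}\label{eq:Qsplit}
Q\le3Q^\flat+3Q^\sharp+C_\delta\,\ee^2(N+|\Xi|^2).
\end{equation}

Items (ii) and (iii) below are versions of the exponential estimates of \cite{JW}. The martingale proof of (ii) is that of Lim--Lu--Nolen \cite{LLN}.

\begin{lemma}\label{lem:conc}
Fix $\tau$ and write $\rho=\rho^\tau$. Let $g$ be a probability density and $H:=H(g|\rho)$.
\begin{enumerate}
\item[(i)] For bounded $\psi$, we have $N\,\E_g\jp{\eta,\psi}^2\le C\|\psi\|_{L^\infty}^2(H+1)$.
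\item[(ii)] For a symmetric kernel with $|k|\le1$, the variable $B:=\iint k\,d\eta\,d\eta$ satisfies $N\,\E_g|B|\le C(H+1)$ and $\rho(|B|>\ep)\le Ce^{-c\ep N}$.
\item[(iii)] For $\delta=\frac12$, we have $\E_gQ\le C(H+\Lambda)$. The same holds for any kernels bounded by $C\jp x$.
\item[(iv)] There are numbers $o_\delta$, depending only on $A$ and $\delta$ and tending to $0$ with $\delta$, and an event $\Bc$ with $\rho(\Bc)\le C_\delta e^{-c_\delta N}$, such that
\[
\E_gQ^\sharp\le o_\delta(H+1)+C\,\E_g\big[(N+|\Xi|^2)\indic_\Bc\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from Hoeffding's inequality and \eqref{eq:DV}.

For (ii), write $N^2B=\sum_{i,j}h_{ij}$, where
\[
h_{ij}:=a_ia_j\iint k\,d(\delta_{\xi_i}-\mu_i)\,d(\delta_{\xi_j}-\mu_j),\qquad |h_{ij}|\le4A^2 .
\]
The diagonal terms contribute $O(N)$. Under $\rho$, the sums $D_j:=\sum_{i<j}h_{ij}$ are martingale differences. Hoeffding's inequality, conditionally on $\xi_j$, gives $\|D_j\|_{L^p}\le C\sqrt{pN}$ for $p\ge2$. Rio's inequality $\|\sum_jD_j\|_{L^p}^2\le(p-1)\sum_j\|D_j\|_{L^p}^2$ from \cite{Rio} then yields $\|NB\|_{L^p}\le Cp$. So $\E_\rho e^{cN|B|}\le C$, which proves both claims.

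For (iii) and (iv), consider kernels with $|\zeta_i(x,y)|\le w(x)$, and set
\[
y_i:=\int\zeta_i(\xi_i,y)\,\eta(dy),\qquad s_i:=\frac{|y_i|}{w(\xi_i)}\le2A,\qquad W:=\sum_iw(\xi_i)^2,
\]
with $s_i:=0$ if $w(\xi_i)=0$. Conditionally on $\xi_i$, the vector $y_i/w(\xi_i)$ is a sum of independent centered terms of size at most $2A/N$, plus a deterministic term of size at most $A/N$. Hence
\begin{equation}\label{eq:cond}
\E_\rho\big[e^{\vartheta Ns_i^2}\indic_{s_i\le r}\,\big|\,\xi_i\big]\le C
\end{equation}
holds with $\vartheta=c$ and $r=2A$. Whenever \eqref{eq:cond} holds and $v>0$, Jensen's inequality with the weights $w(\xi_i)^2/(vN)$ gives
\begin{equation}\label{eq:Jensen}
\E_\rho\Big[\exp\Big(\frac\vartheta v\sum_i|y_i|^2\Big)\indic_{W\le vN,\ \max_is_i\le r}\Big]\le1+\frac{C\,\E_\rho W}{vN}.
\end{equation}

Take first $w=C\jp x$. Then $\E_\rho e^{2cW}\le C^N$, so there is $v_0=v_0(A)$ with $\E_\rho[e^{cW}\indic_{W>v_0N}]\le e^{-N}$. Since $\sum_i|y_i|^2\le4A^2W$, this and \eqref{eq:Jensen} give $\E_\rho\exp(c\sum_i|y_i|^2)\le C$. The contribution of $\bar\om-\om$ to $\E_gQ$ is at most $C\ee^2(H+N)$, and $\ee\le2A$. Now (iii) follows from \eqref{eq:DV}.

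For (iv), we treat the two parts of $Z_i^\sharp$ separately. The part $Z_i^\sharp\indic_{|x|\le L}$ is supported in $|x-y|\le\delta$. With $w=C\jp x$, the independent terms above have variance at most $C\delta^2/N^2$, and the deterministic term is at most $C\delta^2/N$. Bernstein's inequality gives
\[
\rho(s_i>r\,|\,\xi_i)\le C\exp\Big(-\frac{cNr^2}{\delta^2+r}\Big).
\]
So \eqref{eq:cond} holds with $\vartheta=c/\delta^2$ and $r=\delta^2$, and we use \eqref{eq:Jensen} with $v=v_0$. For the part $Z_i^\sharp\indic_{|x|>L}$, take $w=C\jp x\indic_{|x|>L}$, $\vartheta=c$, $r=2A$, and $v=\delta+2\sup_{i,\tau}\int w^2\mu_i^\tau$. Then $v\to0$ as $\delta\to0$, and $\rho(W>vN)\le e^{-c_\delta N}$ by Chernoff's bound.

In both cases $v/\vartheta\to0$ as $\delta\to0$. Let $\Bc$ be the union of the two events excluded in \eqref{eq:Jensen}. Applying \eqref{eq:DV} outside $\Bc$, and the bound $Q^\sharp\le C(N+|\Xi|^2)$ on $\Bc$, proves (iv).
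\end{proof}

\subsection{Dissipation inequalities}
Given a starting time $\sigma\ge0$ and a probability density $g$, write
\[
f_s:=S_sg,\qquad \rho_s:=\rho^{\sigma+s},\qquad F_s:=f_s/\rho_s,\qquad H_s:=H(f_s|\rho_s),
\]
and let $Q_s$ be the function $Q$ at time $\sigma+s$.

\begin{prop}\label{prop:diss}
We have
\begin{equation}\label{eq:finite}
H_s\le Ce^{Cs}(H_0+\Lambda).
\end{equation}
If $F_0$ is bounded, then for every $\delta\in(0,\frac12]$,
\begin{equation}\label{eq:diss}
H_s\le e^{-\lambda s}H_0+\frac12\int_0^se^{-\lambda(s-r)}\,\E_{f_r}Q_r\,dr,
\end{equation}
and there is $C_1=C_1(A)$ such that
\begin{equation}\label{eq:Renyi}
\log\|F_s\|_{L^{q(s)}(\rho_s)}\le\log\|F_0\|_{L^2(\rho_0)}+\Lambda,\qquad q(s):=1+e^{-C_1s}.
\end{equation}
\end{prop}

\begin{proof}
We work with $K^\kappa$ and $\kappa\le1/N$. For convex $\Phi$, let $\Psi'(F)=F\Phi''(F)$. The forward equations for $f$ and $\rho$ give
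\[
\frac d{ds}\int\Phi(F)\rho=-\int\Phi''(F)|\nabla F|^2\rho+\sum_i\int\big(b_i-u(\xi_i)\big)\cdot\nabla_{\xi_i}\Psi(F)\,\rho .
\]
Here
\[
b_i-u(\xi_i)=\int K^\kappa(\xi_i-y)\Big(\frac1N\sum_{j\ne i}a_j\delta_{\xi_j}-\om\Big)(dy)+(K^\kappa-K)*\om(\xi_i).
\]
The last term is $O(\kappa)$ by \eqref{eq:ratio}, and the measure in parentheses does not depend on $\xi_i$. The identity \eqref{eq:divfree} remains true when both kernels are multiplied by $\theta(|x-y|/\kappa)$. Integrating by parts in $\xi_i$, we may therefore replace $K^\kappa$ by $\theta(|x-y|/\kappa)Z_i$ in this formula. Call the resulting vectors $Y_i^\kappa$, and put $Q^\kappa:=\sum_i|Y_i^\kappa|^2$. Then $Q^\kappa\le C_\delta(N+|\Xi|^2)$ and $Q^\kappa\to Q$ pointwise. By Lemma \ref{lem:conc}(iii), for $\delta=\frac12$ and any probability density $\tilde f$,
\begin{equation}\label{eq:crude}
\E_{\tilde f}Q^\kappa\le C_1\big(H(\tilde f|\rho)+\Lambda\big).
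\end{equation}

For $\Phi(F)=F\log F$, Young's inequality and \eqref{eq:LSI} give
\begin{equation}\label{eq:dH}
H_s'\le-\lambda H_s+\tfrac12\E_{f_s}Q^\kappa_s .
\end{equation}
Together with \eqref{eq:crude}, this proves \eqref{eq:finite}.

For $\Phi(F)=F^q$, Young's inequality gives $\frac d{ds}\int F^q\rho\le\frac{q(q-1)}4\int Q^\kappa F^q\rho$. We now let $q$ vary, as in Gross's argument \cite{Gr}. With $\tilde f:=F^q\rho/\int F^q\rho$,
\[
\frac d{ds}\log\|F\|_{L^q(\rho)}\le\frac{q'}{q^2}H(\tilde f|\rho)+\frac{q-1}4\,\E_{\tilde f}Q^\kappa\le\frac{C_1}4(q-1)\Lambda,
\]
by \eqref{eq:crude}, since $q'=-C_1(q-1)$ and $q\le2$. This proves \eqref{eq:Renyi}.

Finally, \eqref{eq:Renyi} makes $|\Xi|^2$ uniformly integrable as $\kappa\to0$. We may thus integrate \eqref{eq:dH} and pass to the limit, which gives \eqref{eq:diss}.
\end{proof}

\section{Main proof}\label{sec:MAIN}
Throughout this section, $\alpha_N:=\frac1N\sum_ia_i$.

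\subsection{Contraction near the mean-field law}
For a test function $\varphi$, consider the Delort--Schochet form \cite{Sc}
\[
B_\varphi(m,m'):=\frac12\iint\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot K(x-y)\,m(dx)\,m'(dy).
\]
Its kernel is symmetric and bounded by $\|\nabla^2\varphi\|_{L^\infty}$. We have $2B_\varphi(G,m)=\jp{m,\Ac\varphi}$, where
\[
\Ac\varphi(y):=\Theta(y)\cdot\nabla\varphi(y)+\int K(x-y)\cdot\nabla\varphi(x)\,G(x)\,dx .
\]
The next lemma is the dual form of the linear stability found in \cite{GW}.

\begin{lemma}\label{lem:lin}
Let $|\alpha|\le A$ and $\|\varphi\|_{C^3_b}\le1$. The solution of $\p_s\varphi_s=(\Lc+\alpha\Ac)\varphi_s$ with $\varphi_0=\varphi$ satisfies $\|\varphi_s\|_{C_b^3}\le C_T$ for $s\le T$, and $\Var_G(\varphi_s)\le Ce^{-s}$ for all $s\ge0$.
\end{lemma}

\begin{proof}
The operator $\Ac$ is bounded from $C_b^3$ to $C_b^2$. The semigroup $e^{s\Lc}$ is bounded on $C_b^3$, and maps $C_b^2$ to $C_b^3$ with norm at most $C(1+s^{-1/2})$. Duhamel's formula gives existence and the first bound.

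Since $\dv(G\Theta)=0$, an integration by parts shows that
\[
\int\psi\,\Ac\psi\,G=\frac12\iint x\cdot K(x-y)\,(\psi G)(x)\,(\psi G)(y)\,dx\,dy .
\]
This vanishes, because $x\cdot K(x-y)=y\cdot K(x-y)$ is antisymmetric in $(x,y)$. So $\Ac$ is skew-symmetric in $L^2(G)$, and $\Ac1=0$. By the Gaussian Poincar\'e inequality,
\[
\frac d{ds}\Var_G(\varphi_s)=-2\int|\nabla\varphi_s|^2G\le-\Var_G(\varphi_s).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:local}
There are $\ep_0\in(0,1)$, $\tau_0\ge0$, $T_1\ge1$, and $N_0$, depending only on $A$, with the following property. If $N\ge N_0$, $\ee^2\le\ep_0$, $\sigma\ge\tau_0$, and $g\le Ne^{\ep_0N}\rho^\sigma$, then
\[
H(S_{T_1}g|\rho^{\sigma+T_1})\le\tfrac12H(g|\rho^\sigma)+C\Lambda .
\]
\end{prop}

\begin{proof}
We use the notation of Proposition \ref{prop:diss}, and write $\eta_s$ for the fluctuation at time $\sigma+s$. Fix $\delta$ so that $3o_\delta\le\lambda$ in Lemma \ref{lem:conc}(iv). We will choose $T=T_1$ next, then an auxiliary $\ep\in(0,1)$, then $\tau_0$ and $\ep_0$, and finally $N_0$. By \eqref{eq:finite},
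\[
H_*:=\sup_{s\le T}H_s\le C_T(H_0+\Lambda).
\]

\emph{Step 1: rare events.} By \eqref{eq:Renyi}, $\|F_s\|_{L^{q(T)}(\rho_s)}\le e^{4\ep_0N}$ for $s\le T$ and $N$ large. H\"older's inequality gives, for every event $\Bc$,
\[
\E_{f_s}\big[(N+|\Xi|^2)\indic_\Bc\big]\le C_TNe^{4\ep_0N}\rho_s(\Bc)^{c_T}.
\]
Call $\Bc$ \emph{rare} if $\rho_s(\Bc)\le C'e^{-c'N}$, with $C',c'$ depending only on $A,T,\ep$. Only three pairs $(C',c')$ will occur. Taking $\ep_0$ small and $N_0$ large, we may assume that
\begin{equation}\label{eq:rare}
\E_{f_s}\big[(N+|\Xi|^2)\indic_\Bc\big]\le1\qquad\text{for each rare event }\Bc .
\end{equation}

\emph{Step 2: smooth observables.} We claim that, for $s\le T$,
\begin{equation}\label{eq:D}
D_s:=\sup_{\|\varphi\|_{C_b^3}\le1}N\,\E\jp{\eta_s,\varphi}^2\le Ce^{-s}H_0+C_T(\ep+e^{-c\tau_0})H_*+C_T\Lambda .
\end{equation}
For a time-dependent test function $\psi$, It\^o's formula and symmetrization give
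\[
d\jp{\om_N,\psi}=\big(\jp{\om_N,(\p_\tau+\Lc)\psi}+B_\psi(\om_N,\om_N)\big)d\tau+\frac{\sqrt2}N\sum_ia_i\nabla\psi(\xi_i)\cdot dW_i .
\]
The mean $\bar\om$ satisfies the same identity without the noise, up to the term $\jp{\bar\om,\nabla\psi\cdot K*(\om-\bar\om)}$. This term is at most $C\ee\|\nabla\psi\|_{L^\infty}$, since $|K|*|\bar\om|\le C$. Also,
\[
B_\psi(\om_N,\om_N)-B_\psi(\bar\om,\bar\om)=\alpha_N\jp{\eta,\Ac\psi}+2B_\psi(\bar\om-\alpha_NG,\eta)+B_\psi(\eta,\eta).
\]
At time $\sigma+r$ we take $\psi=\varphi_{s-r}$, given by Lemma \ref{lem:lin} with $\alpha=\alpha_N$. This yields
\begin{equation}\label{eq:duality}
\jp{\eta_s,\varphi}=\jp{\eta_0,\varphi_s}+\int_0^s\Big(2B_{\varphi_{s-r}}(\bar\om^{\sigma+r}-\alpha_NG,\eta_r)+B_{\varphi_{s-r}}(\eta_r,\eta_r)\Big)dr+\mathcal R,
\end{equation}
where $\mathcal R$ collects the martingale and the term of order $\ee$. Thus $N\,\E\mathcal R^2\le C_T\Lambda$. We estimate the other three terms.

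Under $\rho_0$, the variable $U:=\jp{\eta_0,\varphi_s}$ is an average of $N$ independent centered terms. They are bounded by $C_T$, and have variance at most $Ce^{-s}$ by \eqref{eq:ratio} and Lemma \ref{lem:lin}. By Bernstein's inequality, the event $\{|U|>e^{-s}/C_T\}$ is rare, and
\[
\E_{\rho_0}\exp\big(ce^sNU^2\indic_{|U|\le e^{-s}/C_T}\big)\le C,
\]
with $c,C$ independent of $T$. Hence \eqref{eq:DV} and \eqref{eq:rare} give $N\,\E U^2\le Ce^{-s}H_0+C_T$.

The first integrand in \eqref{eq:duality} is $\jp{\eta_r,\psi'}$ for a deterministic function $\psi'$. Since $\bar\om-\alpha_NG=\frac1N\sum_ia_i(\mu_i-G)$, \eqref{eq:MFconv} gives $\|\psi'\|_{L^\infty}\le C_Te^{-c\tau_0}$. By Lemma \ref{lem:conc}(i), $N\,\E\jp{\eta_r,\psi'}^2\le C_Te^{-c\tau_0}(H_*+1)$.

The second integrand, which we call $B$, is bounded by $C_T$. By Lemma \ref{lem:conc}(ii), the event $\{|B|>\ep\}$ is rare and
\[
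N\,\E B^2\le\ep N\,\E|B|+C_TN\,\mathbb P(|B|>\ep)\le C_T\ep(H_*+1)+C_T .
\]
This proves \eqref{eq:D}.

\emph{Step 3: the entropy.} By Sobolev embedding,
\[
Q^\flat\le N\sup_{|x|\le L}|K_\delta*\eta(x)|^2\le C_\delta N\,\|K_\delta*\eta\|_{H^2(B_{L+1})}^2 .
\]
All derivatives of $K_\delta$ belong to $C_b^3$, so $\E_{f_s}Q^\flat\le C_\delta D_s$. We insert this in \eqref{eq:Qsplit}, and use Lemma \ref{lem:conc}(iv), \eqref{eq:rare}, and \eqref{eq:D}. Since $\delta$ depends only on $A$, we obtain
\[
\tfrac12\E_{f_s}Q_s\le\tfrac\lambda2H_s+Ce^{-s}H_0+C_T(\ep+e^{-c\tau_0}+\ep_0)H_*+C_T\Lambda .
\]
Gr\"onwall's lemma applied to \eqref{eq:diss} gives
\[
H_T\le Ce^{-\lambda T/2}H_0+C_T(\ep+e^{-c\tau_0}+\ep_0)H_0+C_T\Lambda .
\]
Choose $T\ge1$ so that the first coefficient is at most $\frac14$. Then choose $\ep,\tau_0,\ep_0$ so that the second is at most $\frac14$ and Step 1 applies.
\end{proof}

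\subsection{Contraction at macroscopic distance}
We use the main theorem of Fournier--Hauray--Mischler \cite{FHM} in the following form. Let the pairs $(a_i,x_i^0)\in[-A,A]\times\R^2$ be exchangeable, and let their empirical measure converge in probability to a deterministic law $\mathbf m^0$. Assume that $\E|x_1^0|^2$ is bounded, and that the mean entropy $\int f\log f$ of the positions given the circulations is at most a constant times $N$. Assume also that $\mathbf m^0$ has finite conditional entropy and second moment. Then, at each time $t$, the empirical measure of the pairs $(a_i,x_i^t)$ converges in probability to a deterministic law $\mathbf m^t$, and $w^t:=\int a\,\mathbf m^t(da,\cdot)$ is the $L^1$ solution of \eqref{eq:NS} with datum $w^0$.

\begin{prop}\label{prop:global}
For all $R\ge1$ and $\ep>0$, there are $T\ge1$ and $N_1$, depending only on $A,R,\ep$, such that
\[
H(S_Tg|\rho^{\sigma+T})\le\ep N
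\]
whenever $N\ge N_1$, $\sigma\ge0$, and $g\le e^{RN}\gamma$.
\end{prop}

\begin{proof}
By \eqref{eq:DV} with reference $\gamma$, and by Lemma \ref{lem:MF}, every $f$ satisfies
\begin{equation}\label{eq:change}
H(f|\rho^\tau)\le2H(f|\gamma)+\sum_i\log\int\frac{G^2}{\mu_i^\tau}\le2H(f|\gamma)+CNe^{-c\tau}.
\end{equation}
We therefore take as reference the stationary solution $\mu_i=G$, $\om=\alpha_NG$, for which $\Lambda=1$. We fix $\delta=\frac12$. The kernel $Z_i=Z$ is then independent of $i$ and of time, continuous off the diagonal, and bounded by $C\jp x$.

Consider any sequence of circulations and of densities $g\le e^{RN}\gamma$ with $N\to\infty$. We claim that, for each fixed $s$,
\begin{equation}\label{eq:claim}
\limsup\frac1N\E_{S_sg}Q\le C_Re^{-cs}.
\end{equation}
Assume this for now. The quantities $\frac1N\E_{S_sg}Q$ are bounded by $C_R$, by Lemmas \ref{lem:Nash} and \ref{lem:conc}(iii). So \eqref{eq:diss} and Fatou's lemma give $\limsup\frac1NH(S_Tg|\gamma)\le C_Re^{-cT}$. The constants do not depend on the sequence. Choosing $T$ large and using \eqref{eq:change} proves the proposition.

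We turn to \eqref{eq:claim}. Since $\gamma(|\Xi|^2>vN)\le2^Ne^{-vN/8}$, the bound \eqref{eq:Renyi} and H\"older's inequality show that
\begin{equation}\label{eq:moments}
\E_{S_sg'}\big(1+|\Xi|^2/N\big)^3\le C_{R,s}\qquad\text{whenever }g'\le e^{(R+1)N}\gamma .
\end{equation}
In particular $Q/N$ is bounded in $L^2(S_sg)$.

We first reduce to chaotic data. Outside an event of $g$-probability $e^{-N}$, we have $|\Xi|^2\le C_RN$. The initial empirical measure of the pairs $(a_i,\xi_i)$ then lies in a fixed weakly compact set. Partition this set into at most $N$ cells, whose diameters in a metric for weak convergence tend to $0$ as $N\to\infty$. The cells of probability less than $N^{-2}$ have total probability at most $1/N$, so they contribute $o(1)$ to $\frac1N\E_{S_sg}Q$. Conditioning on one of the other cells, we obtain a density $g'\le N^2g\le e^{(R+1)N}\gamma$ such that
\[
\tfrac1N\E_{S_sg'}Q\ge\tfrac1N\E_{S_sg}Q-o(1).
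\]
Pass to a subsequence that realizes the limit superior, and along which the chosen cells converge to a point $\mathbf m^0$. Permute the pairs at random. This makes them exchangeable and does not change $Q$. The conditional density of the positions is still at most $e^{(R+1)N}\gamma$. By subadditivity and lower semicontinuity of the entropy, $\mathbf m^0$ has finite conditional entropy, and its second moment is at most $C_R$. So the theorem of \cite{FHM} applies.

Let $m^s$ be the spatial marginal of $\mathbf m^s$, in self-similar coordinates, and let $\alpha:=\lim\alpha_N=\int w^0$. Lemma \ref{lem:Nash}, subadditivity, and lower semicontinuity give $H(m^s|G)\le C_R$. Hence $m^s$ has a density and $\int\jp x^2m^s\le C_R$. Now
\[
\frac QN=\int\Big|\int Z(x,y)\,(\om_N-\alpha_NG)(dy)\Big|^2\,\frac1N\sum_i\delta_{\xi_i}(dx).
\]
Insert a cutoff $\chi(x/2n)$ in the outer integral, with $n\ge2$. The result is the integral of a bounded, almost everywhere continuous function against the third tensor power of the empirical measure, up to replacing $\alpha_N$ by $\alpha$. Its expectation thus converges to
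\[
\int\chi\Big(\frac x{2n}\Big)\Big|\int Z(x,y)\,(w^s-\alpha G)(y)\,dy\Big|^2m^s(x)\,dx\le C_R\|w^s-\alpha G\|_{L^1}^2\le C_Re^{-cs},
\]
where we used \eqref{eq:MFconv}.

It remains to bound the region $|x|>n$. There $|Z(x,y)|\le C/n$ if $|y|\le n/2$. The total variation of $\om_N-\alpha_NG$ on $\{|y|>n/2\}$ is at most $Cn^{-2}(1+|\Xi|^2/N)$. So this region contributes at most $Cn^{-2}(1+|\Xi|^2/N)^3$ to $Q/N$. By \eqref{eq:moments}, letting $n\to\infty$ proves \eqref{eq:claim}.
\end{proof}

\subsection{Conclusion}
We now combine the three regimes.

\begin{prop}\label{prop:step}
There are $T_*,C_*,N_*$, depending only on $A$, with the following property. Let $N\ge N_*$, $\ee^2\le\ep_0$, and $\sigma\ge\tau_0$. Every $g$ with $H(g|\rho^\sigma)<\infty$ is a convex combination $\sum_{k=1}^3p_kg_k$ of probability densities such that, for some times $t_k\in[1,T_*]$,
\[
\sum_kp_kH(S_{t_k}g_k|\rho^{\sigma+t_k})\le\tfrac12H(g|\rho^\sigma)+C_*\Lambda .
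\]
\end{prop}

\begin{proof}
Let $R:=\max(1,4C_0)$, with $C_0$ from \eqref{eq:Nash}, and let $F:=g/\rho^\sigma$. Let $g_1,g_2,g_3$ be $g$ conditioned on the events
\[
\{F\le e^{\ep_0N}\},\qquad\{e^{\ep_0N}<F\le e^{RN}\},\qquad\{F>e^{RN}\},
\]
and let $p_k$ be their probabilities. Parts with $p_k=0$ are omitted. Put $h_k:=H(g_k|\rho^\sigma)$. Then
\begin{equation}\label{eq:pieces}
\sum_kp_kh_k\le H(g|\rho^\sigma)+\log3,\qquad h_2\ge\ep_0N,\qquad h_3\ge RN .
\end{equation}
It suffices to find $t_k$ such that $p_kH(S_{t_k}g_k|\rho^{\sigma+t_k})\le\frac12p_kh_k+C\Lambda$.

For $k=3$, use \eqref{eq:Nash} and \eqref{eq:pieces}, with $t_3\ge1$ such that $C_0e^{-t_3/2}\le\frac14$.

If $k\in\{1,2\}$ and $p_k<1/N$, then $p_kh_k\le p_k(RN+\log\frac1{p_k})\le R+1$. We take $t_k=1$ and use \eqref{eq:finite}.

If $p_1\ge1/N$, then $g_1\le Ne^{\ep_0N}\rho^\sigma$, and Proposition \ref{prop:local} applies.

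If $p_2\ge1/N$, then $g_2\le e^{(R+C)N}\gamma$ by \eqref{eq:ratio}. Proposition \ref{prop:global} with $\ep=\ep_0/2$ gives a time at which the entropy is at most $\ep_0N/2\le h_2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $N<N_*$ or $\ee^2>\ep_0$, then $N\le C\Lambda$, and \eqref{eq:main} follows from \eqref{eq:Nash}. Assume from now on that $N\ge N_*$ and $\ee^2\le\ep_0$.

By \eqref{eq:finite}, there is $C_2$ such that $H_s\le C_2(H_0+\Lambda)$ for $s\le T_*$. Put
\[
\beta:=\frac{\log2}{T_*},\qquad C_3:=\frac{2C_*}{e^\beta-1},\qquad C_4:=C_2+2C_2C_3 .
\]
We claim that, for all $\sigma\ge\tau_0$, $s\ge0$, and all $g$ of finite entropy,
\begin{equation}\label{eq:ind}
H(S_sg|\rho^{\sigma+s})\le C_4\Lambda+2C_2e^{-\beta s}\big(H(g|\rho^\sigma)-C_3\Lambda\big).
\end{equation}
This holds for $s\le T_*$ by the choice of constants. For $s>T_*$ we argue by induction on $\lfloor s\rfloor$. Decompose $g$ by Proposition \ref{prop:step}, and apply \eqref{eq:ind} to $S_{t_k}g_k$ over the time $s-t_k\le s-1$. Since $e^\beta\le e^{\beta t_k}\le2$, convexity of the entropy gives
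\begin{align*}
H(S_sg|\rho^{\sigma+s})&\le C_4\Lambda+2C_2e^{-\beta s}\sum_kp_ke^{\beta t_k}\big(H(S_{t_k}g_k|\rho^{\sigma+t_k})-C_3\Lambda\big)\\
&\le C_4\Lambda+2C_2e^{-\beta s}\big(H(g|\rho^\sigma)+2C_*\Lambda-e^\beta C_3\Lambda\big),
\end{align*}
which is \eqref{eq:ind}.

Using \eqref{eq:finite} on $[0,\tau_0]$ and \eqref{eq:ind} afterwards, we obtain
\[
H(f^\tau|\rho^\tau)\le C\big(\Lambda+e^{-\beta\tau}H(f^0|\rho^0)\big).
\]
In the original coordinates, this is \eqref{eq:main}. Since $\om_N-\om=\eta+(\bar\om-\om)$, the bound \eqref{eq:emp} follows from Lemma \ref{lem:conc}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iid}]
Condition on the circulations, and apply Theorem \ref{thm:main} with $\mu_i=\mu_{a_i}$ and with $A^2$ in place of $A$. The initial entropy is zero. By Cauchy--Schwarz and independence,
\[
\E\,\ee^2\le\E\int\Big|\frac1N\sum_ia_i\mu_{a_i}^0-\om^0\Big|^2\frac{dx}G\le\frac{A^4}N .
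\]
The chain rule for the entropy gives $H(P_{N,N}^t|(g^t)^{\otimes N})\le C\,\E\Lambda\le C$. The bound for $k<N$ follows from exchangeability and subadditivity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:oseen}]
The reference $\mu_i=G$, $\om=\alpha_NG$ is stationary and has $\Lambda=1$. Thus Theorem \ref{thm:main} reads
\[
H(S_sg|\gamma)\le C\big(1+e^{-cs}H(g|\gamma)\big).
\]
Taking $g=\bar f^1$ and using Lemma \ref{lem:Nash} proves the first assertion.

By convexity, the averages $\frac1T\int_0^TS_s\gamma\,ds$ have entropy at most $C$ relative to $\gamma$. By the Dunford--Pettis theorem, they have a weak limit point $\pi$ in $L^1$ as $T\to\infty$. It is invariant, because $S_s$ is bounded on $L^1$, and $H(\pi|\gamma)\le C$ by lower semicontinuity.

The configurations of distinct points form a connected open set. On it, \eqref{eq:SDEss} is a nonexplosive elliptic diffusion with smooth coefficients, so all its transition probabilities are equivalent to Lebesgue measure. Doob's theorem states that a Markov chain with mutually equivalent transition probabilities and an invariant law converges to that law in total variation from every point \cite{KS}. We apply it to $S_1$. Since the distance to $\pi$ is nonincreasing in time, uniqueness and convergence follow.
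\end{proof}

\end{document}
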